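\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{exam}[prop]{Example}
\newtheorem{nota}[prop]{Notation}

\def\bA{{\mathbb A}}
\def\bF{{\mathbb F}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\cO{{\mathcal O}}
\def\cK{{\mathcal K}}
\def\cI{{\mathcal I}}
\def\cM{{\mathcal M}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fc{{\mathfrak c}}
\def\ff{{\mathfrak f}}
\def\fm{{\mathfrak m}}
\def\fp{{\mathfrak p}}
\def\fP{{\mathfrak P}}
\def\ve{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}
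\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\title{Manin's conjecture for Fano threefolds of self-polar triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Manin's conjecture, with Peyre's constant and a power saving, for infinitely many smooth Fano threefolds over $\bQ$ whose Picard group is generated by the canonical class.
There is one such threefold for each totally real cubic field, and the height is the Euclidean one.
The rational points are spread over infinitely many twists of a cover of degree $4$, and we count these twists by estimating sums of quadratic residue symbols.
For every form of Picard rank $1$ of the same threefold, over any number field, we prove the conjecture on average over the adelic translates of any anticanonical height, and we deduce the predicted upper bound.
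\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Manin's conjecture describes how fast the number of rational points on a Fano variety grows with the height.
Fix a smooth Fano variety $X$ over a number field $F$, and the height $H$ attached to an adelic metric on $-K_X$.
For a subvariety $W\subseteq X$, put
$$N(W,H,B):=\#\{x\in W(F)\mid H(x)\leq B\}.$$
According to \cite{FMT89,BM90,Peyre95,Peyre03}, once a thin set of points is discarded, $N(X,H,B)$ should be asymptotic to
\begin{equation}\label{eq-manin}
c(X,H)\,B(\log B)^{\rho(X)-1}.
\end{equation}
Here $\rho(X)$ denotes the Picard rank over $F$, and $c(X,H)$ is the constant defined by Peyre.

The case of threefolds was taken up by Manin \cite{Manin93}, who obtained linear lower bounds after extending the ground field.
The asymptotic formula is known for flag varieties \cite{FMT89}, toric varieties \cite{BT98}, compactifications of vector groups \cite{CLT02}, and a number of spherical threefolds \cite{BBDG}.
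The threefolds of Picard rank $1$ among these all have index at least $2$.
We know of no published proof of (\ref{eq-manin}) for a smooth Fano threefold with $\Pic(X)=\bZ K_X$, for any choice of anticanonical height.

In this paper, we establish such cases.
Let $K/F$ be a cubic field extension.
Let $(V,q)$ be a nondegenerate quadratic space of dimension $3$ over $F$, and let $b$ be the symmetric bilinear form with $b(z,z)=q(z)$.
A vector $z\in V\otimes_FK$ has three conjugates $z_1,z_2,z_3$.
The equations
\begin{equation}\label{eq-X}
b(z_1,z_2)=b(z_1,z_3)=b(z_2,z_3)=0
\end{equation}
define a subvariety $X=X_{q,K}$ of the Weil restriction to $F$ of the plane $\bP(V\otimes_FK)$.
Its rational points are the $K$-points of the plane whose conjugates form a self-polar triangle for the conic $q=0$.

The variety $X$ is a smooth Fano threefold of degree $30$, and $\Pic(X)=\bZ K_X$.
It belongs to family No.~3--13 of Mori and Mukai, which is type $(2,2,2)$ in \cite{KP}.
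Geometrically, it is the member with automorphism group $\mathrm{PGL}_2\times\mathfrak S_3$ (see \cite{Calabi}), so the $X_{q,K}$ are precisely the forms of Picard rank $1$ of that member.
Gao \cite{Gao26} has shown that the geometric exceptional set of such a form is not Zariski dense.
In the results below, no rational point has to be discarded.

Throughout, we write
$$n:=[K:\bQ],\qquad \eta:=\frac{2}{9(n+1)}.$$
Suppose for the moment that $K$ is totally real and that $q$ is totally positive definite.
An $\cO_F$-lattice $L\subset V$ then defines the Euclidean anticanonical height
\begin{equation}\label{eq-HL}
H_L([z]):=\Nm_{K/\bQ}(q(z))^{1/2}\cdot\bigl|\{a\in K\mid az\in L\otimes\cO_K\}\bigr|,
\end{equation}
where the bars denote the absolute norm of a fractional ideal.

\begin{theo}\label{theo-main}
Suppose that $K$ is totally real, that $q$ is totally positive definite, and that the genus of $L$ consists of one class.
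Then
$$N(X,H_L,B)=c(X,H_L)\,B+O(B^{1-\eta+\ve}).$$
In particular, let $F=\bQ$, let $q$ be the sum of three squares and let $L=\bZ^3$.
Then for every totally real cubic field $K$ we have $c(X,H_L)>0$ and
$$N(X,H_L,B)=c(X,H_L)\,B+O(B^{17/18+\ve}).$$
\end{theo}

The Galois action on the geometric Picard group recovers $K$, so Theorem \ref{theo-main} covers infinitely many isomorphism classes over $\bQ$.
Its second assertion counts the eigenvectors of rational symmetric $3\times3$ matrices whose eigenvalue generates $K$; see Section \ref{sec-examples}, where we also make the constant explicit.
The definite ternary lattices of class number $1$ are enumerated in \cite{KL16}.

The group $G=\SO(q)$ acts on $X$ with an open orbit $U$, and the stabilizer is a form of the Klein four-group.
Compactifications of homogeneous spaces were treated by Gorodnik and Oh \cite{GO11}, and recently in much greater generality by Takloo-Bighash, Tanimoto and Tschinkel \cite{TTT}.
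In those cases of Manin's conjecture the stabilizer is connected.
In our case each $G(F)$-orbit is the image of the rational points of a cover of degree $4$.
It is therefore a thin set, and the main term has to come from the sum over all twists of that cover.

We evaluate this sum for arbitrary $F$, $K$, $q$ and $H$.
An element $g\in G(\bA)$ transforms $H$ into another anticanonical height $H^g$, which has the same Peyre constant (see Section \ref{sec-heights}).
Let $\mu$ be the invariant probability measure on $G(\bA)/G(F)$.

\begin{theo}\label{theo-mean}
Let $F$ be any number field, let $X=X_{q,K}$, and let $H$ be any anticanonical height on $X$.
Then
$$\int_{G(\bA)/G(F)}N(U,H^g,B)\,d\mu(g)=c(X,H)\,B+O(B^{1-\eta+\ve}).$$
\end{theo}

Under the hypotheses of Theorem \ref{theo-main}, the integrand is constant.
In general, we obtain the following bounds for each individual height.

\begin{coro}\label{coro-order}
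In the setting of Theorem \ref{theo-mean}, the following statements are true.
\begin{enumerate}
\item We have $N(X,H,B)\ll B$.
\item If $q$ is anisotropic over $F$ and $X(\bA)\neq\emptyset$, then $N(X,H,B)\asymp B$ as $B\to\infty$.
\end{enumerate}
\end{coro}

We do not prove the asymptotic formula for an arbitrary individual height, and so equidistribution on $X$ remains open.
Our method also does not apply to the other members of family No.~3--13.

The proof combines several ideas from earlier work.
Averaging over $G(\bA)/G(F)$ is the method behind the Siegel--Weil mass formula \cite{Weil}; compare \cite{BR95}.
We parametrize twists in the way that is used to count quartic fields with a given cubic resolvent \cite{CT16}.
Local solubility is detected by residue symbols, with a second main term forced by reciprocity, as in the counts of soluble conics in \cite{Guo95,FI10}.
The bilinear sums are handled by H\"older's inequality, as in \cite{FIMR}.

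\medskip
\noindent
{\bf Notations.}
The following conventions are in force everywhere.
\begin{itemize}
\item $\bA$ is the ring of adeles of $F$. Places of $F$ are written $v$, primes of $F$ are written $\fp$, and primes of $K$ are written $\fP$.
\item $|\fa|$ is the absolute norm of an ideal $\fa$. The symbols $\Nm$ and $\Tr$ without subscripts refer to $K/F$.
\item $r(\fp)$ is the number of primes $\fP\mid\fp$ of degree $1$ over $F$.
\item $\lambda_\fp=\prod_{\fP\mid\fp}(1-|\fP|^{-1})$, and $\lambda_v=1$ for archimedean $v$.
\item $\ve>0$ is arbitrarily small and may change from line to line. Implied constants depend only on $F$, $K$, $q$, the adelic metric and $\ve$.
\end{itemize}

\section{Preliminary}

This section collects the geometry of $X$, the definition of Peyre's constant, and an estimate for character sums.

\subsection{Geometry of the threefold}
Let $R$ be a ring in which $2$ is invertible.
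Let $X_0\subset(\bP^2_R)^3$ be defined by (\ref{eq-X}), where $b$ is the dot product.
Write $E_1\subset X_0$ for the subscheme $[z_2]=[z_3]$, and define $E_2$ and $E_3$ likewise.
Write $\Delta\subset X_0$ for the subscheme $[z_1]=[z_2]=[z_3]$.

\begin{lemm}\label{lemm-geometry}
The scheme $X_0$ has the following properties.
\begin{enumerate}
\item It is smooth of relative dimension $3$ over $R$, with anticanonical bundle $\cO(1,1,1)$.
\item $\Delta$ is a smooth conic, each $E_i$ is a $\bP^1$-bundle over this conic, and $E_i\cap E_j=\Delta$ as schemes for $i\neq j$.
\item The section $\det(z_1,z_2,z_3)$ of $\cO(1,1,1)$ has divisor $E_1+E_2+E_3$.
\item If $R$ is an algebraically closed field, then $X_0$ is rational, and the three hyperplane classes form a basis of $\Pic(X_0)$.
\end{enumerate}
\end{lemm}
\begin{proof}
A linear relation among the differentials of the three equations reads
$$c_{12}z_2+c_{13}z_3=c_{12}z_1+c_{23}z_3=c_{13}z_1+c_{23}z_2=0.$$
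If one $c_{ij}$ vanishes, then all do.
Otherwise the $z_i$ are proportional, and we may rescale them to be equal.
Then any two of the $c_{ij}$ have sum zero, which is impossible since $2$ is invertible.
Together with adjunction, this gives (1).
Assertion (2) follows by substituting $z_2=z_3$, or $z_1=z_2=z_3$, into (\ref{eq-X}).

On $X_0$ we have $z_1\times(z_2\times z_3)=b(z_1,z_3)z_2-b(z_1,z_2)z_3=0$.
Hence $z_2\times z_3=s_1z_1$ for a section $s_1$ of $\cO(-1,1,1)$, whose zero scheme is $E_1$.
Define $s_2$ and $s_3$ by cyclic permutation.
The identity
$$(z_3\times z_1)\times(z_1\times z_2)=\det(z_1,z_2,z_3)\,z_1$$
gives $\det(z_1,z_2,z_3)=s_1s_2s_3$, which is (3).

Finally, forgetting $z_1$ maps $X_0$ onto the flag threefold $b(z_2,z_3)=0$.
This map is an isomorphism away from $E_1$, and it contracts $E_1$ to a curve.
So $X_0$ is rational, and $\Pic(X_0)$ has the basis $\cO(0,1,0)$, $\cO(0,0,1)$, $\cO(E_1)=\cO(-1,1,1)$.
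\end{proof}

Over $\overline F$, the variety $X=X_{q,K}$ becomes $X_0$.
The Galois group permutes the hyperplane classes, and also the $E_i$, as it permutes the $F$-embeddings of $K$.
It follows that $\Pic(X)=\bZ K_X$.
The divisor $E=E_1+E_2+E_3$ and the conic $\Delta$ are defined over $F$, and we put $U:=X\setminus E$.
Computing the Gram determinant of $z_1,z_2,z_3$ shows that $U$ is the locus where $q(z)$ is invertible.

\subsection{Heights and Peyre's constant}\label{sec-heights}
Fix a section $s$ of $-K_X$ over $F$ with divisor $E$.
It is $G$-invariant, because $G$ has no nontrivial characters.
Thus $\omega:=s^{-1}$ is an invariant volume form on $U$.
We give each $F_v$ its self-dual Haar measure, and write $|\omega|_v$ for the resulting measure on $U(F_v)$.

Let $(\|\cdot\|_v)_v$ be an adelic metric on $-K_X$, relative to the normalized absolute values.
For $x\in U(F_v)$, put $H_v(x):=\|s(x)\|_v^{-1}$.
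Then $H=\prod_vH_v$ on $U(F)$, and the local Tamagawa measure on $X(F_v)$ is
$$\tau_v=H_v^{-1}|\omega|_v.$$
For $g=(g_v)\in G(\bA)$, we put $H^g(x):=\prod_vH_v(g_vx)$.
The number $N(U,H^g,B)$ depends only on the coset $gG(F)$.

Since $\Pic(X)=\bZ K_X$, Peyre's factor $\alpha(X)$ equals $1$.
Since $X$ is geometrically rational and $\Pic(X_{\overline F})$ is a permutation module, all Brauer classes on $X$ are constant and $\beta(X)=1$.
The Artin $L$-function of $\Pic(X_{\overline F})$ is $\zeta_K$.
So the constant of \cite{Peyre95} is
\begin{equation}\label{eq-peyre}
c(X,H)=\Bigl(\Res_{s=1}\zeta_K(s)\Bigr)\prod_v\lambda_v\,\tau_v(X(F_v)).
\end{equation}
The product converges absolutely, and it is positive exactly when $X(\bA)\neq\emptyset$.

\subsection{Character sums}
Put $\kappa:=1/(n+1)$, so that $\kappa\leq1/4$ and $\eta=2\kappa/9$.
Ray class characters are allowed to ramify at real places, and by the conductor we mean its finite part.

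\begin{theo}[Landau \cite{Landau}; see also \cite{FI05}]\label{theo-landau}
Let $\chi$ be a primitive ray class character of $K$ with conductor $\ff$.
For $y\geq1$,
$$\sum_{|\fb|\leq y}\chi(\fb)=y\Res_{s=1}L(s,\chi)+O\bigl(|\ff|^{\kappa+\ve}y^{1-2\kappa+\ve}\bigr).$$
\end{theo}

For a finite set $T$ of places of $F$, let $\cI_T$ be the set of integral ideals of $K$ coprime to the primes in $T$.
Let $\cM_T\subset\cI_T$ consist of the $\fb$ for which $\Nm\fb$ is squarefree.
Put $P_T:=\prod_{\fp\in T}|\fp|$ and
\begin{equation}\label{eq-rho}
\rho_T:=\Bigl(\Res_{s=1}\zeta_K(s)\Bigr)\prod_{v\in T}\lambda_v\prod_{\fp\notin T}\lambda_\fp\Bigl(1+\frac{r(\fp)}{|\fp|}\Bigr).
\end{equation}

\begin{lemm}\label{lemm-sums}
Let $y\geq1$.
Then
$$\#\{\fb\in\cM_T\mid|\fb|\leq y\}=\rho_Ty+O\bigl(P_T^\ve y^{1-2\kappa+\ve}\bigr).$$
If $\chi$ is as in Theorem \ref{theo-landau} and is nontrivial, then the sum of $\chi(\fb)$ over $|\fb|\leq y$, with $\fb$ restricted to $\cI_T$ or to $\cM_T$, is $O(P_T^\ve|\ff|^{\kappa+\ve}y^{1-2\kappa+\ve})$.
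\end{lemm}
\begin{proof}
In each case the generating Dirichlet series has the form $L(s,\chi)\sum_ma(m)m^{-s}$.
The second factor is an Euler product over the primes of $F$.
Its local factors are polynomials in $|\fp|^{-s}$ with constant term $1$, bounded degree and bounded coefficients, and they have no linear term when $\fp\notin T$.
Hence $\sum_m|a(m)|m^{-\sigma}\ll P_T^\ve$ for $\sigma=1-2\kappa+\ve>1/2$.
The lemma follows by applying Theorem \ref{theo-landau} at $y/m$ and summing against $a(m)$.
\end{proof}

\section{Constructions}

In this section, we sort the points of $U$ according to twists, and compute the local volume carried by each twist.

\subsection{Twists of the orbit map}
For a field $M\supseteq F$, put $K_M:=K\otimes_FM$ and
$$\Theta(M):=\ker\bigl(\Nm:K_M^\times/K_M^{\times2}\to M^\times/M^{\times2}\bigr).$$
Choose $D\in F^\times$ representing the discriminant of $K/F$, and $d\in F^\times$ representing $D\det q$.
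To $\delta\in\Theta(M)$ we attach the quadratic form
$$q_\delta(a):=d\Tr(\delta a^2)$$
on $K_M$.
It is well defined up to isometry, and it has the same determinant as $q$ modulo squares.

\begin{lemm}\label{lemm-orbits}
The map $[z]\mapsto\delta([z]):=d\,q(z)$ induces a bijection from the set of $G(M)$-orbits on $U(M)$ to $\{\delta\in\Theta(M)\mid q_\delta\cong q\text{ over }M\}$.
The stabilizer in $G(M)$ of any point of $U(M)$ is isomorphic to $\mu_2(K_M)/\{\pm1\}$.
\end{lemm}
\begin{proof}
Every $M$-linear map $K_M\to V\otimes M$ is of the form $t_z(a)=\Tr(az)$ for a unique $z\in V\otimes K_M$.
We have $q(t_z(a))=\sum_{i,j}a_ia_jb(z_i,z_j)$.
So, for $c\in K_M^\times$, the map $t_z$ is an isometry from $\Tr(ca^2)$ to $q$ if and only if $z$ satisfies (\ref{eq-X}) and $q(z)=c$.
Comparing determinants shows that $\delta([z])\in\Theta(M)$, and that the image of the map is as stated.

Suppose that $\delta([z])=\delta([z'])$.
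After rescaling $z'$ we have $q(z)=q(z')$.
Then $g=t_{z'}t_z^{-1}$ is an isometry with $gz=z'$, and one of $\pm g$ lies in $G(M)$.
In the same way, the isometries fixing $[z]$ correspond to the $c\in K_M$ with $q(cz)=q(z)$, that is, to $\mu_2(K_M)$.
Since $\mathrm O(q)=G\times\{\pm1\}$, the last assertion follows.
\end{proof}

Thus the orbit maps $G\to U$ are \'etale covers of degree $4$, and they are twists of one another.
The group $G(F)$ acts freely on $U(F)$, because $K$ is a field.
The stabilizers in $G(F_v)$ have order
$$\gamma_v:=2^{\#\{\text{places of $K$ above }v\}-1}.$$

The pullback $\omega_G$ of $\omega$ under an orbit map is a left invariant form on $G$.
It is also right invariant, so it does not depend on the base point and is defined over $F$.
Put $dg_v=|\omega_G|_v$.
For $x\in U(F_v)$ and measurable $f\geq0$, we have
\begin{equation}\label{eq-orbit-integral}
\int_{G(F_v)}f(g_vx)\,dg_v=\gamma_v\int_{\{y\in U(F_v)\,\mid\,\delta(y)=\delta(x)\}}f\,|\omega|_v.
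\end{equation}
The product $dg=\prod_vdg_v$ is the Tamagawa measure of $G$, and $G(\bA)/G(F)$ has volume $2$ for it \cite{Weil}.

\begin{defi}
For $\delta\in\Theta(F_v)$, let $e_v(\delta)\in\{\pm1\}$ be the product of the Hasse invariants of $q_\delta$ and $q$ over $F_v$.
\end{defi}

If $q_\delta\cong q$ over $F_v$, then $e_v(\delta)=1$, and the converse holds when $v$ is finite.
Hilbert reciprocity gives
\begin{equation}\label{eq-reciprocity}
\prod_ve_v(\delta)=1\qquad\text{for all }\delta\in\Theta(F).
\end{equation}

\subsection{Volumes at good primes}

\begin{nota}\label{nota-S}
Fix a finite set $S$ of places of $F$ containing the archimedean places and the primes dividing twice the absolute discriminant of $K$.
We take $S$ large enough that the following conditions hold.
\begin{itemize}
\item The rings of $S$-integers of $F$ and $K$ are principal ideal domains, and $D$ and $d$ are $S$-units.
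\item $V$ has a self-dual lattice over the $S$-integers. We use it to define smooth models of $X$ and $G$.
\item On these models $s$ has divisor $E_1+E_2+E_3$, and $\omega_G$ has trivial divisor.
\item The metrics outside $S$ come from the model of $X$.
\end{itemize}
\end{nota}

Let $\fp\notin S$, and write $K_\fp=K\otimes_FF_\fp$ and $\cO_{K,\fp}=\cO_K\otimes\cO_\fp$.
For $x\in U(F_\fp)$ we have $H_\fp(x)=|\fp|^{k_\fp(x)}$, where $k_\fp(x)$ is the valuation of $\det(z_1,z_2,z_3)$ for a primitive representative $z$ of $x$.

We call $\delta\in\Theta(F_\fp)$ \textit{unramified} if $\ord_\fP\delta$ is even for every $\fP\mid\fp$.
Suppose that $\delta$ is ramified.
As $\Nm\delta$ is a square, there is exactly one $\fP\mid\fp$ with $\ord_\fP\delta$ even, and this $\fP$ has degree $1$.
We then say that $\delta$ has \textit{type} $\fP$.

When $\ord_\fP\delta$ is even, put $\leg{\delta}{\fP}=1$ if $\delta$ is a square in $K_\fP$, and $\leg{\delta}{\fP}=-1$ otherwise.
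A unit of $K_\fP$ is a square if and only if its norm to $F_\fp$ is a square.
So these symbols identify the unramified subgroup of $\Theta(F_\fp)$ with the group of sign vectors indexed by the $\fP\mid\fp$ and having product $1$.
We record the consequence.

\begin{lemm}\label{lemm-distinct}
The unramified subgroup of $\Theta(F_\fp)$ has order $\gamma_\fp$.
Its characters $\leg{\cdot}{\fP}$, for $\fP\mid\fp$ of degree $1$, are nontrivial and pairwise distinct.\qed
\end{lemm}

For $\delta\in\Theta(F_\fp)$ and $k\geq0$, define
$$w_\fp(\delta,k):=\gamma_\fp\cdot|\omega|_\fp\bigl(\{x\in U(F_\fp)\mid\delta(x)=\delta,\ k_\fp(x)=k\}\bigr).$$

\begin{prop}\label{prop-local}
Let $\fp\notin S$ and $\delta\in\Theta(F_\fp)$.
\begin{enumerate}
\item If $\delta$ is unramified, then
$$e_\fp(\delta)=1,\qquad w_\fp(\delta,0)=1-|\fp|^{-2},\qquad w_\fp(\delta,1)=0.$$
\item If $\delta$ has type $\fP$, then
$$e_\fp(\delta)=\leg{-D\delta}{\fP},\qquad w_\fp(\delta,0)=0,\qquad w_\fp(\delta,1)=(1-|\fp|^{-2})(1+e_\fp(\delta)).$$
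\end{enumerate}
\end{prop}
\begin{proof}
Represent $\delta$ by an element whose valuations are all $0$ or $1$.
We first compute the signs.
In case (1), the forms $q_\delta$ and $q$ are both unimodular and have the same determinant, so they are isometric.
In case (2), the restriction of $q_\delta$ to $\cO_{K,\fp}$ splits as
\begin{equation}\label{eq-jordan}
\langle d\delta_\fP\rangle\perp\varpi q',
\end{equation}
where $\varpi$ is a uniformizer of $F_\fp$ and $q'$ is a unimodular binary form.
The determinant of $q'$ is $D\delta_\fP$ modulo squares.
Since $q$ is isotropic over $F_\fp$, we have $q_\delta\cong q$ if and only if $q_\delta$ is isotropic.
This happens if and only if $q'$ is isotropic modulo $\fp$, and the formula for $e_\fp(\delta)$ follows.

If $e_\fp(\delta)=-1$, then all $w_\fp(\delta,k)$ vanish by Lemma \ref{lemm-orbits}.
So assume that $e_\fp(\delta)=1$, choose $z$ with $q(z)=d\delta$ satisfying (\ref{eq-X}), and identify $V\otimes F_\fp$ with $(K_\fp,q_\delta)$ by $t_z$.
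The group $G(F_\fp)$ is transitive on self-dual lattices, and $G(\cO_\fp)$ has volume $1-|\fp|^{-2}$.
The coordinates of $z$ in a basis of a self-dual lattice $\Lambda\subset K_\fp$ form the trace-dual basis, so their $\cO_\fp$-span is $d\delta\Lambda$.
Hence the value of $k_\fp([z])$, computed with respect to $\Lambda$, is the $\cO_\fp$-length of $\cO_{K,\fp}\Lambda/\Lambda$.
By (\ref{eq-orbit-integral}),
\begin{equation}\label{eq-lattices}
w_\fp(\delta,k)=(1-|\fp|^{-2})\cdot\#\{\Lambda\text{ self-dual for }q_\delta\mid\operatorname{length}(\cO_{K,\fp}\Lambda/\Lambda)=k\}.
\end{equation}

Given such a lattice $\Lambda$, let $J$ be the $q_\delta$-dual of $\cO_{K,\fp}\Lambda$.
This is a fractional ideal, and
$$J\subseteq\Lambda\subseteq\cO_{K,\fp}\Lambda=\delta^{-1}J^{-1}.$$
The quotient $\delta^{-1}J^{-1}/J\cong\cO_{K,\fp}/\delta J^2$ has length $2k$.
Thus $k=0$ occurs only when $\delta$ is unramified, and then exactly for $\Lambda=\cO_{K,\fp}$.

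Suppose that $k=1$.
Then $\Lambda/J$ is killed by $\fp$ and generates $\delta^{-1}J^{-1}/J$ over $\cO_{K,\fp}$.
So $\delta J^2$ divides $\fp\cO_{K,\fp}$ and has norm $\fp^2$.
It follows that $\delta$ is ramified and that $J=\cO_{K,\fp}$.
Conversely, let $\delta$ be ramified.
By (\ref{eq-jordan}), the self-dual lattices containing $\cO_{K,\fp}$ correspond to the isotropic lines of $q'$ modulo $\fp$, and there are two of these.
Both lattices have colength $1$ in $\delta^{-1}\cO_{K,\fp}$.
Neither has $k=0$, so both have $k=1$.
\end{proof}

The classes of a given type form a coset of the unramified subgroup.
Summing over $\delta$ and using Lemma \ref{lemm-distinct}, we get
\begin{equation}\label{eq-small-contact}
\tau_\fp(\{k_\fp\leq1\})=(1-|\fp|^{-2})\Bigl(1+\frac{r(\fp)}{|\fp|}\Bigr).
\end{equation}

\subsection{Volumes near the boundary}
For the remaining local contributions, upper bounds will be enough.

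\begin{lemm}\label{lemm-tail}
The following estimates hold.
\begin{enumerate}
\item For $\fp\notin S$ and $k\geq1$, we have $|\omega|_\fp(\{k_\fp=k\})\ll|\fp|^{\lfloor k/3\rfloor}$.
\item For every place $v$ and every $\sigma>2/3$, the integral $\int_{U(F_v)}H_v^{-\sigma}|\omega|_v$ is finite.
\end{enumerate}
\end{lemm}
\begin{proof}
For (1), note that the model of $X$ becomes $X_0$ over an unramified extension of $\cO_\fp$.
Let $k_i$ be the order of contact of $x\in U(F_\fp)$ with $E_i$, and let $j$ be its order of contact with $\Delta$.
By Lemma \ref{lemm-geometry}, we have $k_\fp(x)=k_1+k_2+k_3$, and the minimum of any two of the $k_i$ is $j$.
Hence $(k_1,k_2,k_3)$ is a permutation of $(j,j,j+t)$ with $t\geq0$.

The measure $\tau_\fp$ gives mass $|\fp|^{-3m}$ to each residue class modulo $\fp^m$.
If $t=0$, then $x$ lies in one of $O(|\fp|^j)$ classes modulo $\fp^j$, since $\Delta$ is a smooth curve.
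If $t>0$, then the component $E_i$ with $k_i=j+t$ is fixed by Frobenius, so it is a smooth surface over $\cO_\fp$.
In this case $x$ lies in one of $O(|\fp|^{j+2t})$ classes modulo $\fp^{j+t}$.
In both cases, the points with given $(j,t)$ have $\tau_\fp$-measure $O(|\fp|^{-2j-t})$.
As $H_\fp=|\fp|^{3j+t}$ on them, their $|\omega|_\fp$-measure is $O(|\fp|^j)$.
Summing over $j\leq k/3$ gives (1).

The integral in (2) equals $\int\|s\|_v^{\sigma-1}d\tau_v$, and we may assume that $\sigma<1$.
A local equation of $E$ vanishes to order at most $3$ at every point.
By Weierstrass preparation, in suitable analytic coordinates it is a unit times a monic polynomial of degree at most $3$ in the first coordinate.
Since $3(1-\sigma)<1$, H\"older's inequality applied to the linear factors bounds the integral over that coordinate, uniformly in the other two.
Now (2) follows from the compactness of $X(F_v)$.
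\end{proof}

\section{Distribution of twists}\label{sec-twists}

In this section, we count the elements of $\Theta(F)$ with the weights found in Proposition \ref{prop-local}.
Let $T\supseteq S$ be a finite set of places.
Put
$$P:=P_T,\qquad\gamma_T:=\prod_{v\in T}\gamma_v,\qquad\Theta(F_T):=\prod_{v\in T}\Theta(F_v).$$
Note that $\gamma_T\leq4^{\#T}\ll P^\ve$.

For $\delta\in\Theta(F)$, let $\delta_T$ be its image in $\Theta(F_T)$.
Let $\fm(\delta)\in\cM_T$ be the product of the types of $\delta$ at the primes $\fp\notin T$ where it is ramified.
For $\xi\in\Theta(F_T)$, define
$$A_T(\xi,Y):=\sum_{\substack{\delta\in\Theta(F),\ \delta_T=\xi\\|\fm(\delta)|\leq Y}}\ \prod_{\fp\mid\Nm\fm(\delta)}(1+e_\fp(\delta)).$$

\begin{theo}\label{theo-twists}
Suppose that $e_v(\xi_v)=1$ for every $v\in T$.
Then, uniformly in $T$, $\xi$ and $Y>0$,
$$A_T(\xi,Y)=\frac{2\rho_T}{\gamma_T}\,Y+O\bigl(P^{3/4+\ve}Y^{1-\eta+\ve}\bigr).$$
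\end{theo}

\subsection{Parametrization by ideals}
Let $\Theta^0_T\subset\Theta(F)$ be the subgroup of classes that are unramified outside $T$.

\begin{lemm}\label{lemm-orders}
We have $\#\Theta^0_T=\gamma_T$ and $\#\Theta(F_T)=\gamma_T^2$.
\end{lemm}
\begin{proof}
Let $T_K$ be the set of places of $K$ above $T$, so that $\gamma_T=2^{\#T_K-\#T}$.
All the norm maps below are surjective on square classes, because $\Nm a=a^3$ for $a$ in the base field.

The ring $\cO_{K,T}$ of $T$-integers of $K$ is a principal ideal domain.
So $\Theta^0_T$ is the kernel of the norm on $T$-units modulo squares.
By the unit theorem, the source and target of this map have orders $2^{\#T_K}$ and $2^{\#T}$.

The group $F_v^\times/F_v^{\times2}$ has order $4/|2|_v$.
By the product formula, these orders multiply to $4^{\#T}$ over $v\in T$.
The corresponding product for $K$ is $4^{\#T_K}$.
\end{proof}

Consider the homomorphism
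$$\iota:K^\times\to\Theta(F),\qquad\iota(a)=a\Nm a.$$
The same formula defines a map on $(K\otimes F_v)^\times$, which induces the identity on $\Theta(F_v)$.
So the local map is surjective, and for $\fp\notin S$ it sends $\cO_{K,\fp}^\times$ onto the unramified subgroup.

Choose a generator of each nonzero prime ideal of $\cO_{K,T}$.
By multiplicativity, this gives a generator $a_\fm$ of each fractional ideal $\fm$, and we put $\delta_\fm:=\iota(a_\fm)$.
For $\fm\in\cM_T$, an inspection of valuations shows that $\fm(\delta_\fm)=\fm$.
Hence
\begin{equation}\label{eq-param}
\Theta^0_T\times\cM_T\to\Theta(F),\qquad(u,\fm)\mapsto u\delta_\fm
\end{equation}
is a bijection.

\subsection{Ray class characters}
Let $\psi$ be a character of $\Theta(F_T)$, and let $\fa\in\cM_T$.
For $\delta\in\Theta(F)$ unramified at the primes dividing $\Nm\fa$, put
$$\leg{\delta}{\fa}:=\prod_{\fP\mid\fa}\leg{\delta}{\fP},\qquad\varphi_{\psi,\fa}(\delta):=\psi(\delta_T)\leg{\delta}{\fa}.$$

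\begin{defi}
The pair $(\psi,\fa)$ is \textit{admissible} if $\varphi_{\psi,\fa}$ is trivial on $\Theta^0_T$.
In this case, for $\fb\in\cI_T$, we put $\chi_{\psi,\fa}(\fb):=\varphi_{\psi,\fa}(\delta_\fb)$ if $\fb$ is coprime to $\Nm\fa$, and $\chi_{\psi,\fa}(\fb):=0$ otherwise.
\end{defi}

\begin{lemm}\label{lemm-characters}
Let $(\psi,\fa)$ and $(\psi,\fa')$ be admissible.
\begin{enumerate}
\item On ideals coprime to $T$ and to $\Nm\fa$, the function $\chi_{\psi,\fa}$ agrees with a ray class character of $K$ whose conductor has norm $O(P^3|\fa|^2)$.
\item This character is trivial only if $\psi=1$ and $\fa=(1)$.
\item The characters attached to $(\psi,\fa)$ and $(\psi,\fa')$ are equal only if $\fa=\fa'$.
\end{enumerate}
\end{lemm}
\begin{proof}
Extend $\chi_{\psi,\fa}$ multiplicatively to fractional ideals of $\cO_{K,T}$ coprime to $\Nm\fa$.
Let $a\in K^\times$ be a unit at all primes above $\Nm\fa$, and let $\fb=a\cO_{K,T}$.
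Then $\delta_\fb\in\iota(a)\Theta^0_T$, so admissibility gives
\begin{equation}\label{eq-principal}
\chi_{\psi,\fa}(\fb)=\psi(\iota(a)_T)\leg{\iota(a)}{\fa}.
\end{equation}
The right side is a product of local characters of $a$ of order at most $2$, at the places above $T$ and $\Nm\fa$.
The local character at $\fP\mid\fa$ is trivial, because $a_\fP$ enters the $\fP$-component of $\iota(a)$ only through its square.
At the other primes outside $S$, the local characters are at most tamely ramified.
So (\ref{eq-principal}) equals $1$ whenever $a$ is totally positive and congruent to $1$ modulo
$$\ff_S\cdot\prod_{\fp\in T\setminus S}\fp\cO_K\cdot(\Nm\fa)\fa^{-1},$$
where $\ff_S$ depends only on $S$.
This proves (1).

By weak approximation for $a$, we may prescribe $\iota(a)$ arbitrarily at the places in $T$, and as any unramified class at the primes dividing $\Nm(\fa\fa')$.
Assertions (2) and (3) then follow from (\ref{eq-principal}) and Lemma \ref{lemm-distinct}.
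\end{proof}

\begin{lemm}\label{lemm-bilinear}
Fix $\psi$, and let $1\leq A\leq C$.
Let $\fa$ run over the ideals with $|\fa|\leq2A$ for which $(\psi,\fa)$ is admissible, and for each of them let $I_\fa\subseteq[1,C]$ be an interval.
Then
$$\sum_\fa\Bigl|\sum_{\fb\in\cM_T,\ |\fb|\in I_\fa}\chi_{\psi,\fa}(\fb)\Bigr|\ll P^{3\kappa+\ve}A^{1-\kappa/2}C^{1+\ve}.$$
\end{lemm}
\begin{proof}
Write $\chi_\fa=\chi_{\psi,\fa}$.
On the integers, the indicator function of $I_\fa$ is given by $\ell\mapsto\int_{-1/2}^{1/2}c_\fa(t)\exp(2\pi i\ell t)\,dt$, where $|c_\fa(t)|\leq\min(C,|t|^{-1})$.
At the cost of a factor $O(\log2C)$, it therefore suffices to bound
$$\Sigma:=\sum_\fa\Bigl|\sum_{\fb\in\cI_T,\ |\fb|\leq C}\beta(\fb)\chi_\fa(\fb)\Bigr|$$
for arbitrary coefficients with $|\beta(\fb)|\leq1$.

Apply H\"older's inequality with the exponent $m=n+1=1/\kappa$.
Since $\chi_\fa$ is completely multiplicative, we obtain
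$$\Sigma^m\ll A^{m-1}\sum_{\fc\in\cI_T,\ |\fc|\leq C^m}\beta_m(\fc)\sum_\fa\alpha(\fa)\chi_\fa(\fc),$$
where $|\alpha(\fa)|=1$, and $\beta_m(\fc)\ll C^\ve$ by the divisor bound.
The Cauchy--Schwarz inequality in $\fc$ gives
$$\Sigma^{2m}\ll A^{2m-2}C^{m+\ve}\sum_{\fa,\fa'}\Bigl|\sum_{\fc\in\cI_T,\ |\fc|\leq C^m}\chi_\fa(\fc)\chi_{\fa'}(\fc)\Bigr|.$$
The terms with $\fa=\fa'$ contribute $O(AC^m)$ to the double sum.
For $\fa\neq\fa'$, Lemma \ref{lemm-characters} shows that $\chi_\fa\chi_{\fa'}$ comes from a nontrivial character whose conductor has norm $O(P^3A^4)$.
We apply Lemma \ref{lemm-sums}, with the primes dividing $\Nm(\fa\fa')$ added to $T$.
These terms contribute
$$\ll A^2(P^3A^4)^\kappa C^{m-2}(PC)^\ve\leq P^{3\kappa}AC^m(PC)^\ve,$$
because $4\kappa\leq1$ and $A\leq C$.
Thus $\Sigma^{2m}\ll P^{3\kappa+\ve}A^{2m-1}C^{2m+\ve}$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{theo-twists}}
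\begin{proof}
If $Y<1$, then the sum is empty, and the assertion holds because $\rho_T\ll1$.
So let $Y\geq1$.

For $\fa\in\cM_T$, put $e_\fa:=\prod_{\fp\mid\Nm\fa}e_\fp$.
The weight of $\delta$ in $A_T(\xi,Y)$ is $\sum_{\fa\fb=\fm(\delta)}e_\fa(\delta)$.
By the hypothesis on $\xi$, Proposition \ref{prop-local}(1) and (\ref{eq-reciprocity}), we have $e_\fa(\delta)=e_\fb(\delta)$ in each term.
Exchanging $\fa$ and $\fb$ in the terms with $|\fa|>|\fb|$, we rewrite the weight as
$$\sum_{\fa\fb=\fm(\delta)}h(\fa,\fb)\,e_\fa(\delta),\qquad h(\fa,\fb):=\mathbf 1_{|\fa|<|\fb|}+\mathbf 1_{|\fa|\leq|\fb|}.$$

Write $\delta=u\delta_\fa\delta_\fb$ as in (\ref{eq-param}).
The class $u\delta_\fb$ is unramified at the primes dividing $\Nm\fa$, so Proposition \ref{prop-local}(2) gives
$$e_\fa(\delta)=e_\fa(\delta_\fa)\leg{u\delta_\fb}{\fa}.$$
We detect the condition $\delta_T=\xi$ by the characters $\psi$ of $\Theta(F_T)$, and then sum over $u\in\Theta_T^0$.
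Only admissible pairs survive.
By Lemma \ref{lemm-orders},
\begin{equation}\label{eq-expanded}
A_T(\xi,Y)=\frac1{\gamma_T}\sum_{(\psi,\fa)\text{ admissible}}\psi\bigl(\xi\cdot(\delta_\fa)_T\bigr)e_\fa(\delta_\fa)\sum_{\substack{\fb\in\cM_T\\|\fb|\leq Y/|\fa|}}h(\fa,\fb)\chi_{\psi,\fa}(\fb).
\end{equation}
The condition that $\Nm\fa$ and $\Nm\fb$ be coprime is built into $\chi_{\psi,\fa}$.
The inner sum vanishes unless $|\fa|\leq Y^{1/2}$.

By Lemma \ref{lemm-sums}, the pair $\psi=1$, $\fa=(1)$ contributes
$$\frac{2\rho_T}{\gamma_T}Y+O\bigl(P^\ve Y^{1-2\kappa+\ve}\bigr).$$
There are $O(P^\ve)$ characters $\psi$, so it remains to bound the other terms for a fixed $\psi$.

For $|\fa|\leq Y^{4/9}$, we use Lemmas \ref{lemm-sums} and \ref{lemm-characters}.
These terms contribute
$$\ll(PY)^\ve\sum_{|\fa|\leq Y^{4/9}}(P^3|\fa|^2)^\kappa\Bigl(\frac Y{|\fa|}\Bigr)^{1-2\kappa}\ll P^{3\kappa+\ve}Y^{1-2\kappa/9+\ve}.$$
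We split the other $\fa$ into $O(\log2Y)$ ranges $A<|\fa|\leq2A$ with $Y^{4/9}\leq A\leq Y^{1/2}$.
By Lemma \ref{lemm-bilinear} with $C=Y/A$, each range contributes
$$\ll P^{3\kappa+\ve}Y^{1+\ve}A^{-\kappa/2}\ll P^{3\kappa+\ve}Y^{1-2\kappa/9+\ve}.$$
Since $\eta=2\kappa/9$ and $3\kappa\leq3/4$, the theorem follows.
\end{proof}

\section{Examples}\label{sec-examples}

We now spell out the case of the standard lattice.

\begin{nota}\label{nota-squares}
Let $F=\bQ$, let $q$ be the sum of three squares, and let $L=\bZ^3$.
Let $K$ be a totally real cubic field with discriminant $D$, class number $h_K$ and regulator $R_K$.
For a prime $p$, put
$$m_p:=\frac1{\gamma_p}\sum_{\delta\in\Theta(\bQ_p)}\sum_\Lambda\frac1{[\cO_{K,p}\Lambda:\Lambda]},$$
where $\Lambda$ runs over the lattices in $K_p$ that have an orthonormal basis for $q_\delta$.
\end{nota}

\begin{prop}\label{prop-squares}
In the situation of Notation \ref{nota-squares}, we have the following.
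\begin{enumerate}
\item A point $[z]\in\bP^2(K)$ lies in $X(\bQ)$ if and only if $z$ is an eigenvector of a rational symmetric matrix, with an eigenvalue that generates $K$.
\item $X(\bQ)\neq\emptyset$, and hence $c(X,H_L)>0$.
\item Peyre's constant is
$$c(X,H_L)=\frac{48\,h_KR_K}{D}\prod_p\lambda_pm_p,\qquad\text{and}\qquad m_p=1+\frac{r(p)p+1}{p(p-1)}\ \text{ for }p\nmid2D.$$
\end{enumerate}
\end{prop}
\begin{proof}
The conjugates of an eigenvector as in (1) have distinct eigenvalues, so they are orthogonal.
Conversely, let $[z]\in X(\bQ)$ and $K=\bQ(\theta)$.
Then $\Tr(\theta zz^{t}/q(z))$ is a rational symmetric matrix, and it sends $z$ to $\theta z$.

By a theorem of Bender \cite{Bender}, every monic polynomial over $\bQ$ of odd degree with only real roots is the characteristic polynomial of a rational symmetric matrix.
Applied to the minimal polynomial of $\theta$, this gives (2).

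For (3), identify $-K_X$ with $\cO(1,1,1)$ so that $s=\det(z_1,z_2,z_3)/\sqrt D$.
Then $H_\infty=\sqrt D$ on $X(\bR)$, which is a single $G(\bR)$-orbit.
At a prime $p$, the value $H_p([z])$ is the index of the $\bZ_p$-span of the coordinates of $z$ in their $\cO_{K,p}$-span.
The argument for (\ref{eq-lattices}) therefore gives
$$\tau_\infty(X(\bR))=\frac{\vol G(\bR)}{4\sqrt D},\qquad\tau_p(X(\bQ_p))=m_p\vol\SO_3(\bZ_p).$$
The lattice $\bZ^3$ has class number $1$, and $\SO_3(\bZ)$ has order $24$.
Hence
$$\vol G(\bR)\prod_p\vol\SO_3(\bZ_p)=2\cdot24.$$
The formula for the constant now follows from (\ref{eq-peyre}) and $\Res_{s=1}\zeta_K(s)=4h_KR_K/\sqrt D$.

For $p\nmid2D$, the lattices of index $1$ contribute $1$ to $m_p$, as in Proposition \ref{prop-local}.
So $m_p=\#X(\bF_p)/\#U(\bF_p)$.
Lang's theorem gives $\#U(\bF_p)=p^3-p$, and Lemma \ref{lemm-geometry} gives $\#E(\bF_p)=(p+1)(r(p)p+1)$.
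\end{proof}

\begin{exam}
Let $\theta=2\cos(2\pi/7)$ and $K=\bQ(\theta)$, so that $D=49$.
If $\sigma$ generates the Galois group, then $X(\bQ)$ is the set of points $(x:y:w)\in\bP^2(K)$ with
$$x\sigma(x)+y\sigma(y)+w\sigma(w)=0.$$
One such point is $(1:\theta:\theta^2-1)$, since it is an eigenvector of
$$\begin{pmatrix}0&1&0\\1&0&1\\0&1&-1\end{pmatrix}.$$
Its coordinates form a basis of $\cO_K$, so it has the least possible height $\sqrt D=7$.
\end{exam}

\section{Supplements}

\subsection{Proof of Theorem \ref{theo-mean}}
\begin{proof}
Write $M(B)$ for the integral in the theorem.
For each $\delta\in\Theta(F)$ with $q_\delta\cong q$, choose a point $x_\delta\in U(F)$ in the corresponding orbit.
Recall that $G(F)$ acts freely on $U(F)$ and that $d\mu=dg/2$.
Unfolding gives
\begin{equation}\label{eq-unfold}
M(B)=\frac12\sum_{\substack{\delta\in\Theta(F)\\q_\delta\cong q}}\vol\Bigl\{g\in G(\bA)\Bigm|\prod_vH_v(g_vx_\delta)\leq B\Bigr\}.
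\end{equation}

We partition $G(\bA)$ according to the finite set $T=S\cup\{\fp\notin S\mid k_\fp(g_\fp x_\delta)\geq2\}$.
Put
$$\Omega_T:=\prod_{v\in S}U(F_v)\times\prod_{\fp\in T\setminus S}\{k_\fp\geq2\},\qquad H_T:=\prod_{v\in T}H_v,\qquad c_T:=\prod_{\fp\notin T}(1-|\fp|^{-2}),$$
and let $|\omega|_T$ be the product measure on $\Omega_T$.
Let $\fp\notin T$.
By Proposition \ref{prop-local}, $k_\fp(g_\fp x_\delta)$ is $1$ if $\delta$ is ramified at $\fp$, and $0$ otherwise.
So the product of the local heights outside $T$ is $|\fm(\delta)|$, where $\fm(\delta)$ is taken relative to $T$.
By the same proposition and (\ref{eq-orbit-integral}), the part of the volume in (\ref{eq-unfold}) belonging to $T$ is
$$c_T\gamma_T\prod_{\fp\mid\Nm\fm(\delta)}(1+e_\fp(\delta))\cdot|\omega|_T\bigl(\{x\in\Omega_T\mid\delta(x)=\delta_T,\ H_T(x)|\fm(\delta)|\leq B\}\bigr).$$

This expression makes sense for every $\delta\in\Theta(F)$, and it vanishes when $q_\delta\not\cong q$.
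Indeed, the Hasse--Minkowski theorem then gives a place $v$ at which the two forms are not isometric.
If $v\in T$, the set being measured is empty.
If $v\notin T$, then $\delta$ is ramified at $v$ and $e_v(\delta)=-1$.
We may therefore sum over all of $\Theta(F)$.
All terms are nonnegative, so we can interchange sums and integrals to get
$$M(B)=\frac12\sum_{T\supseteq S}c_T\gamma_T\int_{\Omega_T}A_T\Bigl(\delta(x),\frac B{H_T(x)}\Bigr)\,|\omega|_T.$$

For $x\in\Omega_T$ we have $e_v(\delta(x_v))=1$ at all $v\in T$, so Theorem \ref{theo-twists} applies.
By (\ref{eq-rho}) and (\ref{eq-small-contact}), its main term contributes $B$ times
\begin{align*}
&\sum_{T\supseteq S}c_T\rho_T\int_{\Omega_T}H_T^{-1}|\omega|_T\\
&\qquad=\Bigl(\Res_{s=1}\zeta_K(s)\Bigr)\prod_{v\in S}\lambda_v\tau_v(X(F_v))\sum_{T\supseteq S}\ \prod_{\fp\in T\setminus S}\lambda_\fp\tau_\fp(\{k_\fp\geq2\})\prod_{\fp\notin T}\lambda_\fp\tau_\fp(\{k_\fp\leq1\}).
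\end{align*}
The last sum is the expansion of $\prod_{\fp\notin S}\lambda_\fp\tau_\fp(X(F_\fp))$; it converges because $\tau_\fp(\{k_\fp\geq2\})\ll|\fp|^{-2}$ by Lemma \ref{lemm-tail}.
By (\ref{eq-peyre}), the main term is $c(X,H)B$.

Put $\sigma=1-\eta+\ve$, so that $\sigma>17/18$.
The error term contributes
$$\ll B^\sigma\sum_{T\supseteq S}\gamma_TP_T^{3/4+\ve}\int_{\Omega_T}H_T^{-\sigma}|\omega|_T.$$
By Lemma \ref{lemm-tail}, the integrals at the places in $S$ are finite, and the sum over $T$ is
$$\ll\prod_{\fp\notin S}\Bigl(1+O\Bigl(|\fp|^{3/4+\ve}\sum_{k\geq2}|\fp|^{\lfloor k/3\rfloor-17k/18}\Bigr)\Bigr).$$
The inner sum is $O(|\fp|^{-11/6})$, its largest term being the one with $k=3$.
Each factor is therefore $1+O(|\fp|^{-13/12+\ve})$, and the product converges.
\end{proof}

\subsection{Proof of Theorem \ref{theo-main} and Corollary \ref{coro-order}}
\begin{proof}[Proof of Theorem \ref{theo-main}]
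Since $K$ is totally real and $q$ is totally positive definite, we have $q(z)\neq0$ for every nonzero $z\in V\otimes K$.
So $X(F)=U(F)$.

The height (\ref{eq-HL}) comes from the metric on $\cO(1)$ over $\bP(V\otimes K)$ that is given by $q$ at the real places and by $L$ at the finite places.
Its norm from $K$ to $F$ is an adelic metric on $\cO(1,1,1)\cong-K_X$.
This metric and the section $s$ are both invariant under
$$\cK:=\prod_{v\mid\infty}G(F_v)\times\prod_\fp\SO(L\otimes\cO_\fp).$$
Hence $N(U,H_L^g,B)$ depends only on the double coset $\cK gG(F)$.
As $V$ has odd dimension, these double cosets correspond to the classes in the genus of $L$.
By assumption there is only one, and the asymptotic formula follows from Theorem \ref{theo-mean}.

The lattice $\bZ^3$ has class number $1$, and $\eta=1/18$ when $F=\bQ$.
The constant is positive by Proposition \ref{prop-squares}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro-order}]
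The Galois group permutes the $E_i$ transitively, so $E(F)=\Delta(F)$.
The conic $\Delta$ has anticanonical degree $6$, and hence $N(\Delta,H,B)\ll B^{1/3}$.
It is thus enough to count points on $U$.

Let $\mathcal C\subset G(\bA)$ be compact.
Outside a finite set of places, the components of the elements of $\mathcal C$ preserve $H_v$.
At each of the other places, $H_v(g_vx)/H_v(x)$ extends to a positive continuous function on $G(F_v)\times X(F_v)$.
So there is a constant $C\geq1$ such that
$$N(U,H^g,B/C)\leq N(U,H,B)\leq N(U,H^g,CB)\qquad\text{for all }g\in\mathcal C.$$

Take $\mathcal C$ with nonempty interior, and integrate the second inequality over its image in $G(\bA)/G(F)$.
This gives $N(U,H,B)\ll M(CB)\ll B$, which is (1).

If $q$ is anisotropic, then $G(\bA)/G(F)$ is compact, and we can choose $\mathcal C$ mapping onto it.
The first inequality then gives $N(U,H,B)\geq M(B/C)$.
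Since $c(X,H)>0$ when $X(\bA)\neq\emptyset$, assertion (2) follows from Theorem \ref{theo-mean}.
\end{proof}

\end{document}
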